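\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=24mm,a4paper]{geometry}
\usepackage{hyperref}
\numberwithin{equation}{section}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}

\newcommand{\eps}{\varepsilon}
\newcommand{\dd}{\,\mathrm{d}}
\newcommand{\R}{\mathbb R}
\newcommand{\T}{\mathbb T}
\newcommand{\cC}{\mathcal C}
\newcommand{\cE}{\mathcal E}
\newcommand{\cF}{\mathcal F}
\newcommand{\cG}{\mathcal G}
\newcommand{\cH}{\mathcal H}
\newcommand{\cL}{\mathcal L}
\newcommand{\cN}{\mathcal N}
\newcommand{\cR}{\mathcal R}
\newcommand{\cS}{\mathcal S}
\newcommand{\cT}{\mathcal T}
\newcommand{\cX}{\mathcal X}
\newcommand{\cY}{\mathcal Y}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}
\DeclareMathOperator{\sgn}{sgn}

\title[On the three regimes of neoclassical transport]{On the banana, plateau and Pfirsch--Schl\"uter regimes of neoclassical transport}
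\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove the large aspect ratio laws of neoclassical transport in a tokamak, starting from the drift-kinetic equation with the exact linearized Landau--Coulomb operator. For the ion heat conductivity and the poloidal rotation, we obtain asymptotic formulas which hold uniformly over all collision frequencies. They contain the banana, plateau and Pfirsch--Schl\"uter laws with their exact constants, as well as the two transitions between them. In the weakly collisional range we also identify the whole electron transport matrix, including the bootstrap current. The proof combines hypocoercive estimates with the analysis of a boundary layer around the trapped particles.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}\label{sec:1}

In a toroidal magnetic field, collisions between charged particles produce fluxes of mass and heat across the magnetic surfaces, and a current along them. These \emph{neoclassical} fluxes set the lowest level of losses that a fusion device can reach. They are computed from the drift-kinetic equation, which governs the departure $Mh$ of the distribution of guiding centres from the Maxwellian $M(v)=(2\pi)^{-3/2}e^{-|v|^2/2}$. On one magnetic surface of an axisymmetric device, and in dimensionless variables, it takes the form \cite{HH,HeS}
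\begin{equation}\label{dke}
\cT h+\nu\,\cL h=-\cT u,\qquad
\cT=r\,\xi\,\partial_\theta+r\,(1-\xi^2)\,\frac{J'}{2J}\,\partial_\xi .
\end{equation}
Here $\theta\in\T=\R/2\pi\mathbb Z$ is proportional to arc length along the field, $v\in\R^3$, $r=|v|$ and $\xi=v_3/r$. All functions of $v$ are invariant under rotations about the $v_3$ axis. The operator $\cL\ge0$ is the linearized Landau operator, $\nu>0$ is the ratio of the collision frequency to the transit frequency, and $u$ is a given thermodynamic force. The field strength $B$ enters through
\[
J(\theta)=\frac{\max B}{B(\theta)}=1+\eps\,b_\eps(\theta),
\]
where $\eps$ is the inverse aspect ratio. We assume throughout that
\begin{equation}\label{hyp}
b_\eps,\,b\in C^\infty(\T),\qquad \min b_\eps=0,\qquad b_\eps\to b\ \text{ in } C^2(\T)\text{ as }\eps\to0,\qquad b\not\equiv0 .
\end{equation}
Circular surfaces correspond to $b=1+\cos\theta$, but any number of magnetic wells is allowed. The measure $\mathrm d\theta$ is normalized to have mass one.

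Our aim is to determine the fluxes as $\eps\to0$, with no restriction on $\nu$. The main example is the response of the ions to a temperature gradient, for which
\[
u=a(r)\,v_3\,J,\qquad a(r)=\frac{r^2-5}{2}.
\]
The heat conductivity $\chi$ and the rotation coefficient $k$, which does not depend on $\theta$, are then
\[
\chi=-\iint h\,\cT u\;JM\dd v\dd\theta,\qquad k=J\int h\,v_3\,M\dd v .
\]
With $\nu_*=\nu/\eps^{3/2}$, physical theory predicts three regimes:
\begin{itemize}
\item[$(i)$] the \emph{banana} regime $\nu_*\ll1$, where $\chi\propto\nu\sqrt\eps$ and $k\approx1.17$;
\item[$(ii)$] the \emph{plateau} regime $\eps^{3/2}\ll\nu\ll1$, where $\chi\propto\eps^2$ does not depend on $\nu$, and $k=-1/2$;
\item[$(iii)$] the \emph{Pfirsch--Schl\"uter} regime $\nu\gg1$, where $\chi\propto\nu\eps^2$.
\end{itemize}

This picture goes back to Pfirsch and Schl\"uter \cite{PS} and to Galeev and Sagdeev \cite{GS}. Rosenbluth, Hazeltine and Hinton \cite{RHH} obtained the banana coefficients from a variational principle, and the bootstrap current was predicted at about the same time \cite{BCT}. The first transition was studied by Hinton and Rosenbluth \cite{HR}, the second one in \cite{RCH}, and the collisional rotation in \cite{Haz}. We refer to \cite{HH,HiS,HeS} for reviews and to \cite{TPCC} for a recent extension. These works rest on formal expansions. Alongside them there are fitted formulas \cite{CH,SAL}, variational bounds \cite{vRH}, and accurate solvers, either for a pitch-angle model \cite{MONKES} or for more complete collision operators \cite{LE,Frei}.

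On the mathematical side, the coercivity of $\cL$ in velocity is well understood \cite{DL,Guo,MS}. Hypocoercivity \cite{Vil,DMS,AAMN} explains how transport passes this coercivity on to the space variable, but it gives inequalities rather than sharp asymptotics. The rigorous result closest to our problem seems to be that of Hairer and Pavliotis \cite{HP}, who determine the small friction limit of the diffusion coefficient of a Langevin particle in a fixed periodic potential. Three further difficulties arise for \eqref{dke}. There are two competing small parameters. The collision operator is nonlocal and has no spectral gap. Finally, it conserves momentum, which is damped only through the vanishing inhomogeneity of the field. To our knowledge, the three-regime law has not been proved before, even for the pitch-angle model.

We prove it here for the exact Landau operator, together with both transitions. The argument starts from the entropy identity
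\begin{equation}\label{entropy}
\chi=\nu\iint h\,\cL h\;JM\dd v\dd\theta .
\end{equation}
For small $\nu$ the dissipation concentrates in a layer $|\xi|\lesssim\delta$, with $\delta\simeq\max(\eps^{1/2},\nu^{1/3})$, in which \eqref{entropy} controls $\partial_\xi h$ but not $h$. We therefore use only test functions whose image under $\cT$ is an exact derivative in $\xi$. One explicit function of this kind gives the sharp a priori bound. It also writes each flux as a \emph{linear} functional of $\partial_\xi h$ which is continuous for the dissipation norm. Weak convergence is then enough, and no regularity of $h$ near the trapped-passing boundary is needed. The localization in pitch angle, the use of constants of motion as trial functions, and the determination of $k$ by momentum balance are ideas from \cite{RHH,HR,HiS}.

The layer problem is solved in Section \ref{sec:2} (Theorem \ref{th:layer}), where the method appears in its simplest form. In Section \ref{sec:3} we turn to \eqref{dke}. Theorem \ref{th:weak} gives the transport coefficients of ions and electrons for $\nu\to0$, and Theorem \ref{th:ion} gives $\chi$ and $k$ uniformly in $\nu\in(0,\infty)$.

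\section{The boundary layer problem}\label{sec:2}

Let $\Omega=\T\times\R$. In this section $(\cdot,\cdot)$ and $\|\cdot\|$ are the scalar product and the norm of $L^2(\Omega)$, and $\la y\ra=(1+y^2)^{1/2}$. For $p\in[0,1]$ and $\lambda>0$ we consider
\begin{equation}\label{layer}
\cS_pH-\lambda\,\partial_y^2H=-\frac{b'}{2},\qquad \cS_p=y\,\partial_\theta+\frac p2\,b'(\theta)\,\partial_y .
\end{equation}
For a sinusoidal $b$, this equation appears in \cite{HR}, in the collisional damping of a nonlinear plasma wave \cite{ZK}, and in viscous critical layers \cite{Hab}.

We take $g=\partial_yH$ as the unknown. A function $\phi\in C_c^1(\Omega)$ is called \emph{admissible} if $\int y\,\phi\dd y$ does not depend on $\theta$. In that case
\[
\Psi_p\phi=\int_{-\infty}^y y'\,\partial_\theta\phi(\theta,y')\dd y'+\frac p2\,b'\phi
\]
has compact support and $\partial_y\Psi_p\phi=\cS_p\phi$. The weak form of \eqref{layer} is
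\begin{equation}\label{layer:w}
\big(g,\Psi_p\phi+\lambda\,\partial_y\phi\big)=-\frac12\int_\Omega b'\phi\qquad\text{for all admissible }\phi .
\end{equation}

\subsection{Main result}
Let $\hat b_m$ be the Fourier coefficients of $b$. We introduce the positive constants
\begin{equation}\label{const}
c_b=\int_0^\infty\Big(\frac1{\sqrt t}-\frac1{\bar y(t)}\Big)\dd t,\quad\text{where }\ \bar y(t)=\int_\T\sqrt{t+b}\dd\theta,
\qquad\Phi(\infty)=\frac\pi4\sum_{m\in\mathbb Z}|m|\,|\hat b_m|^2 .
\end{equation}

\begin{theorem}\label{th:layer}
For $p\in[0,1]$ and $\lambda>0$, problem \eqref{layer:w} has a unique solution $g_{p,\lambda}\in L^2(\Omega)$. Moreover:
\begin{itemize}
\item[$(i)$] $\lambda\|g_{0,\lambda}\|^2=\Phi(\infty)$ for all $\lambda>0$;
\item[$(ii)$] the function $\Phi(\lambda)=\lambda\|g_{1,\lambda}\|^2$ is continuous, satisfies $0<\Phi(\lambda)\le C\lambda$, and
\[
\lim_{\lambda\to0}\frac{\Phi(\lambda)}\lambda=c_b,\qquad\lim_{\lambda\to\infty}\Phi(\lambda)=\Phi(\infty).
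\]
\end{itemize}
\end{theorem}

\subsection{Preliminary results}
Let $\cR_p$ be the space of pairs $(g,Y)\in L^2(\Omega)^2$ such that $(g,\Psi_p\phi)+(Y,\partial_y\phi)=0$ for all admissible $\phi$. The first lemma uses transport to recover the part of a function which $\partial_y$ does not see.

\begin{lemma}\label{lem:skew}
If $(g,Y)\in\cR_p$, there is $K\in L^2_{\rm loc}(\Omega)$ with $\partial_yK=g$ and $\cS_pK=\partial_yY$ in the sense of distributions. Furthermore $(g,Y)=0$.
\end{lemma}

\begin{proof}
Let $K_0=\int_0^yg$. The distribution $D=\cS_pK_0-\partial_yY$ vanishes on smooth admissible functions. Fix $\phi_1\in C_c^\infty(\R)$ with $\int y\phi_1\dd y=1$. Given $\phi\in C^\infty_c(\Omega)$, set $\eta(\theta)=\int y\phi\dd y$. Then $\phi-\eta\phi_1$ is admissible, so $D(\phi)=D(\eta\phi_1)$. The map $\eta\mapsto D(\eta\phi_1)$ is bounded on $H^1(\T)$ and vanishes on constants. It thus equals $\int\alpha\,\eta'\dd\theta$ for some $\alpha\in L^2(\T)$, and $K=K_0+\alpha$ has the required properties. By Hardy's inequality, $K/\la y\ra\in L^2(\Omega)$.

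Let $\zeta$ be smooth, equal to $1$ on $(-\infty,1]$ and to $0$ on $[2,\infty)$, and set $\zeta_R=\zeta((y^2-pb)/R^2)$. Since $\cS_p\zeta_R=0$, we have $\cS_p(\zeta_RK)=\zeta_R\partial_yY$. We test this equation against the convolution of $\zeta_RK$ with an even mollifier in $\theta$. The contribution of $y\partial_\theta$ vanishes. As the mollifier concentrates, that of $b'\partial_y$ tends to a multiple of $\int b'\partial_y(\zeta_RK)^2=0$. Hence
\[
(\zeta_R^2\,g,Y)=-2\,(\zeta_RK\,\partial_y\zeta_R,Y).
\]
As $|\partial_y\zeta_R|\le C\la y\ra^{-1}\mathbf 1_{|y|\ge R}$, the right hand side tends to zero when $R\to\infty$.
\end{proof}

We next build a corrector which removes the source of \eqref{layer} at infinity. Fix $\Gamma\in C^\infty(\R)$ with $\Gamma(t)=0$ for $t\le1$ and $\Gamma(t)=\sqrt t$ for $t\ge2$. The function $\vartheta(y)=y-\sgn(y)\Gamma(y^2)$ is smooth, odd and compactly supported. Let $\omega\in\{0,1\}$, where $\omega=0$ is allowed only if $p=1$, and set
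\begin{equation}\label{corr}
\psi^{p,\omega}=-\,b\,\sgn(y)\int_0^1\Gamma'(y^2-tpb)\dd t-(1-\omega)\,\vartheta,\qquad\Theta^\omega=\frac\omega2\,b'\vartheta .
\end{equation}
Both functions are odd in $y$, and $|\partial_y\psi^{p,\omega}|\le C\la y\ra^{-2}$ uniformly in $p$. We have
\[
p\,\psi^{p,1}=\sgn(y)\big[\Gamma(y^2-pb)-\Gamma(y^2)\big],\qquad \psi^{1,0}=\sgn(y)\,\Gamma(y^2-b)-y .
\]
Since $\cS_p(y^2-pb)=0$, it follows that $\cS_p\psi^{p,\omega}=-b'/2+\partial_y\Theta^\omega$, the case $p=0$ being obtained by continuity. Thus, for admissible $\phi$,
\begin{equation}\label{corr:w}
(\partial_y\psi^{p,\omega},\Psi_p\phi)+(\Theta^\omega,\partial_y\phi)=-\frac12\int_\Omega b'\phi .
\end{equation}

The second lemma takes the place of uniqueness when $\lambda=0$.

\begin{lemma}\label{lem:banana}
Let $g\in L^2(\Omega)$ and $s\in\R$ satisfy
\begin{itemize}
\item[$(a)$] $(g,\Psi_1\phi)=-\frac s2\int_\Omega b'\phi$ for all admissible $\phi$;
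\item[$(b)$] $(g,\partial_y\phi)=0$ for all $\phi=\sgn(y)\,\gamma(y^2-b)$ with $\gamma\in C_c^\infty(0,\infty)$.
\end{itemize}
Then $(g,\partial_y\psi^{1,0})=s\,c_b$.
\end{lemma}

\begin{proof}
By \eqref{corr:w}, $(g-s\partial_y\psi^{1,0},0)\in\cR_1$. Since $\cS_1(\psi^{1,0}+y)=0$, Lemma \ref{lem:skew} provides $K\in L^2_{\rm loc}$ with $\partial_yK=g+s$ and $\cS_1K=0$. The part $K_o$ of $K$ which is odd in $y$ also solves $\cS_1K_o=0$. It is therefore invariant under the flow of the smooth divergence free field $\cS_1$.

In the trapped region $\{y^2<b\}$, almost every orbit is a closed curve symmetric under $y\mapsto-y$, so $K_o=0$ there. In $\{y>\sqrt b\}$ we use the coordinates $\theta$ and $t=y^2-b>0$, in which $\cS_1=y\partial_\theta$ and $\mathrm dy=\mathrm dt/(2y)$. There $K_o=N(t)$ for some $N\in H^1_{\rm loc}(0,\infty)$. The even part of $g$ is thus
\[
g_e=-s\ \text{ on }\{y^2<b\},\qquad g_e=2|y|N'(t)-s\ \text{ on }\{y^2>b\}.
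\]
Condition $(b)$ says that $\int g_e\dd\theta=2\bar yN'-s$, taken at fixed $t$, is a constant $C_0$. By the Cauchy--Schwarz inequality, $C_0^2/\bar y\le\int g_e^2\,|y|^{-1}\dd\theta$. The right hand side is integrable in $t$ and $1/\bar y$ is not. Hence $C_0=0$ and $g_e=s(|y|/\bar y-1)$ on $\{y^2>b\}$. As $\partial_y\psi^{1,0}=2|y|\Gamma'(t)-1$ is even, we obtain
\[
(g,\partial_y\psi^{1,0})=2s\int_\T\sqrt b\dd\theta+s\int_0^\infty\Big(\int_\T\frac{\mathrm d\theta}{\sqrt{t+b}}-\frac1{\bar y(t)}\Big)\dd t
=s\lim_{R\to\infty}\Big(2\bar y(R)-\int_0^R\frac{\mathrm dt}{\bar y(t)}\Big).
\]
Since $\bar y(R)-\sqrt R\to0$, the last limit is $c_b$.
\end{proof}

\subsection{Proof of Theorem \ref{th:layer}}
For admissible $\phi$ we have $(\Psi_p\phi,\partial_y\phi)=-(\cS_p\phi,\phi)=0$, so that
\[
\|\Psi_p\phi+\lambda\partial_y\phi\|^2=\|\Psi_p\phi\|^2+\lambda^2\|\partial_y\phi\|^2 .
\]
By \eqref{corr:w}, the right hand side of \eqref{layer:w} is then a bounded linear functional of $\Psi_p\phi+\lambda\partial_y\phi\in L^2(\Omega)$, and the Riesz theorem gives a solution. The difference $g$ of two solutions satisfies $(g,\lambda g)\in\cR_p$, so it vanishes by Lemma \ref{lem:skew}.

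The pair $(g_{p,\lambda}-\partial_y\psi^{p,\omega},\lambda g_{p,\lambda}-\Theta^\omega)$ belongs to $\cR_p$, and $(\partial_y\psi^{p,\omega},\Theta^\omega)=0$ by parity. Lemma \ref{lem:skew} therefore gives
\begin{equation}\label{rep:layer}
\lambda\,\|g_{p,\lambda}\|^2=\big(g_{p,\lambda},\ \lambda\,\partial_y\psi^{p,\omega}+\Theta^\omega\big).
\end{equation}

For $p=0$, equation \eqref{layer} is solved by $H=\sum_{m\ne0}H_m(y)e^{im\theta}$ with
\[
H_m(y)=-\frac{im\hat b_m}2\int_0^\infty e^{-imyt-\lambda m^2t^3/3}\dd t .
\]
Item $(i)$ follows from Plancherel's formula:
\[
\int_\R|H_m'|^2\dd y=\frac{m^4|\hat b_m|^2}4\,\frac{2\pi}{|m|}\int_0^\infty t^2e^{-2\lambda m^2t^3/3}\dd t=\frac{\pi|m|\,|\hat b_m|^2}{4\lambda}.
\]

We turn to $(ii)$ and write $g_\lambda=g_{1,\lambda}$. If $\phi_0\in C_c^\infty(\R)$ is even with integral one, then $b'\phi_0$ is admissible and \eqref{layer:w} shows that $g_\lambda\ne0$. Lemma \ref{lem:skew} applied to $(g_\lambda-g_{\lambda'},\lambda g_\lambda-\lambda'g_{\lambda'})$ yields $\lambda\|g_\lambda-g_{\lambda'}\|\le|\lambda-\lambda'|\,\|g_{\lambda'}\|$, so $\Phi$ is continuous.

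Identity \eqref{rep:layer} with $\omega=0$ reads $\|g_\lambda\|^2=(g_\lambda,\partial_y\psi^{1,0})$. Hence $g_\lambda$ is bounded and $\Phi(\lambda)\le C\lambda$. The functions $\phi$ in Lemma \ref{lem:banana}$(b)$ are admissible and odd, with $\Psi_1\phi=0$, so each $g_\lambda$ satisfies $(b)$. Every weak limit of $g_\lambda$ as $\lambda\to0$ thus satisfies $(a)$ and $(b)$ with $s=1$, and $\Phi(\lambda)/\lambda\to c_b$.

Finally, let $\lambda\ge1$ and $p=\lambda^{-2/3}$. By uniqueness, $g_{p,1}(\theta,y)=p^{-1}g_\lambda(\theta,y/\sqrt p)$, so $\Phi(\lambda)=\|g_{p,1}\|^2$. By \eqref{rep:layer} with $\omega=1$, the family $g_{p,1}$ is bounded, and by uniqueness it converges weakly to $g_{0,1}$ as $p\to0$. Since $\partial_y\psi^{p,1}\to\partial_y\psi^{0,1}$ in $L^2(\Omega)$, identity \eqref{rep:layer} gives $\Phi(\lambda)\to\|g_{0,1}\|^2=\Phi(\infty)$. \qed

\section{The drift-kinetic equation}\label{sec:3}

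From now on $0<\eps\le\eps_0$, where $\eps_0$ is so small that $b_\eps$ is bounded in $C^2$ and $\int|b_\eps'|^2\dd\theta$ is bounded away from zero. Unless stated otherwise, constants do not depend on $\eps$ or $\nu$.

\subsection{Functional framework}
Let $A(z)=|z|^{-1}(I-z\otimes z/|z|^2)$ and $Z\ge0$. The operator $\cL$ is associated in $L^2(M\mathrm dv)$ with the symmetric form $e=e_0-e_1$, where
\[
e_0(f,g)=\int\sigma\nabla f\cdot\nabla g\,M\dd v,\qquad
e_1(f,g)=\iint A(v-v_*)\nabla f(v_*)\cdot\nabla g(v)\,M(v)M(v_*)\dd v\dd v_*,
\]
and $\sigma=A*M+ZA$. Ions correspond to $Z=0$. Electrons, which also scatter on heavy ions of charge $Z$, correspond to $Z>0$. We have $A*M=\nabla^2G$ for the radial function $G=|\cdot|*M$, which satisfies
\[
G'(r)=\Big(1-\frac1{r^2}\Big)\operatorname{erf}\Big(\frac r{\sqrt2}\Big)+\sqrt{\frac2\pi}\,\frac{e^{-r^2/2}}r .
\]
With $\sigma_\parallel=G''\asymp\la r\ra^{-3}$ and $\sigma_\perp=(G'+Z)/r\asymp\la r\ra^{-1}+Z/r$, this gives
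\begin{equation}\label{e0}
e_0(f,f)=\int\Big(\sigma_\parallel\,|\partial_rf|^2+r\Lambda(r)\,(1-\xi^2)\,|\partial_\xi f|^2\Big)M\dd v,\qquad\Lambda(r)=\frac{\sigma_\perp(r)}{r^3}.
\end{equation}
We also write $M\mathrm dv=\mathrm dm(r)\dd\xi$, where $\mathrm dm=2\pi r^2M\dd r$.

Let $\cH$ be the Hilbert space of axisymmetric $f\in H^1_{\rm loc}(\R^3)$ for which
\[
\|f\|_\cH^2=e_0(f,f)+\int\la v\ra^{-1}f^2M\dd v<\infty,
\]
and let $\cH_\infty$ consist of those $f$ with $\la v\ra^Nf\in\cH$ for all $N$. The kernel of $e$ is spanned by $1,a,v_3$ if $Z=0$, and it is $\cN=\operatorname{span}(1,a)$ if $Z>0$. We denote by $\Pi$ the orthogonal projection of $L^2(M\mathrm dv)$ onto this kernel, which extends to $\cH$, and set $f^\perp=f-\Pi f$. We use two estimates on the collision operator:
\begin{equation}\label{coer}
C^{-1}\|f^\perp\|_\cH^2\le e(f,f)\le2\,e_0(f,f),\qquad|e_1(f,g)|\le C\,\|f\|_\cH\,\|\nabla g\|_{L^1(M\mathrm dv)} .
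\end{equation}
For $Z=0$, the lower bound is the coercivity estimate of Guo \cite{Guo} applied to $\sqrt Mf$; see \cite[Theorem 1.2]{MS} with $\gamma=-3$. For $Z>0$ it follows from this case, because the additional term of $e_0$ controls the square of $\int fv_3M\dd v=\frac12\int r(1-\xi^2)\partial_\xi f\,M\dd v$. The two upper bounds follow from the Cauchy--Schwarz inequality and $\sup_v\int|v-v_*|^{-2}\la v_*\ra^3M(v_*)\dd v_*<\infty$.

We work in $\cX=L^2(\T;\cH)$, with
\[
\la f,g\ra=\iint f\,g\;JM\dd v\dd\theta,\qquad\cE(f,g)=\int_\T e(f,g)\,J\dd\theta .
\]
The space $\cC$ of test functions consists of those $\varphi$ with $\la v\ra^N\varphi\in\cX$ and $\la v\ra^N\partial_\theta\varphi\in L^2(M\mathrm dv\dd\theta)$ for all $N$. It is dense in $\cX$, and $\cT$ is antisymmetric on $\cC$ for $\la\cdot,\cdot\ra$. Parity always refers to $\xi\mapsto-\xi$. It is preserved by $\cL$ and reversed by $\cT$. We say that $f\in\cX$ solves $\cT f+\nu\cL f=S$ if $\nu\cE(f,\varphi)-\la f,\cT\varphi\ra=\la S,\varphi\ra$ for all $\varphi\in\cC$. In particular, \eqref{dke} means
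\begin{equation}\label{weak}
\la h+u,\cT\varphi\ra=\nu\,\cE(h,\varphi)\qquad\text{for all }\varphi\in\cC .
\end{equation}

A \emph{force} is a function $u=v_3\big(c^+(r)J+c^-(r)/J\big)$, where $c^\pm v_3\in\cH_\infty$ do not depend on $\eps$ or $\nu$. Its \emph{profile} is $c=c^++c^-$. With $w=v_3/J$, a direct computation gives
\begin{equation}\label{Tu}
\cT(v_3J)=\eps\,b_\eps'\,\frac{r^2(1+\xi^2)}2,\qquad\cT w=\frac{\eps\,b_\eps'}{J^2}\,W,\qquad W=\frac{r^2(1-3\xi^2)}2 .
\end{equation}
When $Z=0$, a force with $u=\Pi u$ has the solution $h=-u$, which carries no flux. We therefore always assume that the force in \eqref{dke} satisfies $\Pi u=0$, which is automatic for $Z>0$.

\begin{proposition}\label{prop:wp}
Equation \eqref{dke} has a solution $h\in\cX$, unique modulo $\cN$. If $Z=0$, then $k=J\int hv_3M\dd v$ does not depend on $\theta$.
\end{proposition}

For $Z>0$ we set $k=0$. In both cases $h-kw-h^\perp$ is then independent of $\xi$. If $\tilde u$ is any force, the corresponding \emph{transport coefficient} is
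\[
\chi(u,\tilde u)=-\la h,\cT\tilde u\ra .
\]

\subsection{Main results}
With $c_b$ and $\Phi$ as in Theorem \ref{th:layer}, we define measures on $(0,\infty)$ by
\[
\mathrm d\mu_0=c_b\,\sigma_\perp\dd m,\qquad\mathrm d\mu_\lambda=r^3\,\Phi\big(\lambda\Lambda(r)\big)\dd m\quad\text{for }0<\lambda\le\infty .
\]
Our first result covers the banana regime, the plateau regime and the transition between them, for both species.

\begin{theorem}\label{th:weak}
Assume \eqref{hyp} and $Z\ge0$, and let $u,\tilde u$ be forces with profiles $c,\tilde c$ and $\Pi u=0$. Suppose that $\eps\to0$, $\nu\to0$ and $\nu_*=\nu/\eps^{3/2}\to\lambda\in[0,\infty]$. Set $k_\lambda=-\int c\dd\mu_\lambda/\int\mathrm d\mu_\lambda$ if $Z=0$, and $k_\lambda=0$ if $Z>0$. Then $k\to k_\lambda$, and
\[
\frac{\chi(u,\tilde u)}{\nu\sqrt\eps}\to\int(c+k_0)\,\tilde c\dd\mu_0\quad\text{if }\lambda=0,\qquad
\frac{\chi(u,\tilde u)}{\eps^2}\to\int(c+k_\lambda)\,\tilde c\dd\mu_\lambda\quad\text{if }\lambda>0 .
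\]
\end{theorem}

For electrons, the classical forces are $u_1=v_3J$, $u_2=av_3J$ and $u_3=\cL^{-1}(v_3)/J$. The last one involves the Spitzer function. It is a force by Lemma \ref{lem:inv} below and the rotation invariance of $\cL$. The coefficients $\chi(u_i,u_j)$ with $i,j\le2$ give the fluxes of particles and heat. The averaged parallel flow driven by $u_1$ or $u_2$, that is, the bootstrap current, is $\la h,w\ra=-\chi(u_i,u_3)/\nu$. The coefficients $\chi(u_3,u_1)$ and $\chi(u_3,u_3)$ give the Ware pinch and the correction to the Spitzer conductivity. Theorem \ref{th:weak} identifies all of them.

Our second result describes the ions at every collision frequency. Let $Z=0$, $u=av_3J$ and $\chi=\chi(u,u)$. For the profile $c=a$ we set
\[
K_1(\lambda)=k_\lambda,\qquad\cF(\lambda)=\int(a+k_\lambda)^2\dd\mu_\lambda .
\]
The second transition is described by a problem in a uniform field. With $U=a\,r^2(1+\xi^2)/2$, we look for $H\in\cX$ and $K_2\in\R$ such that
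\begin{equation}\label{flat}
v_3\partial_\theta H+\nu\cL H=-b'\,(U+K_2W),\qquad\iint b'\,WHM\dd v\dd\theta=0,\qquad\int_\T\Pi H\dd\theta=0,
\end{equation}
and we set $\cG(\nu)=-\iint b'UHM\dd v\dd\theta$. Finally, let
\[
\kappa=\int av_3\,\cL^{-1}(av_3)\,M\dd v,\qquad\widehat V=\kappa^{-1}\cL^{-1}(av_3),\qquad\widehat W=\cL^{-1}W,
\]
so that $\kappa>0$ is the parallel heat conductivity, and let
\[
m_0=\sqrt2-\ln(1+\sqrt2),\qquad\chi_{\rm pl}=3\sqrt{2\pi}\sum_{m\in\mathbb Z}|m|\,|\hat b_m|^2 .
\]

\begin{theorem}\label{th:ion}
Assume \eqref{hyp}. For each $\nu>0$, problem \eqref{flat} has a unique solution $(H,K_2(\nu))$. The functions $\cF,\cG,K_1,K_2$ are continuous on $(0,\infty)$, the first two are positive, and
\begin{equation}\label{uniform}
\lim_{\eps\to0}\ \sup_{\nu>0}\ \left\{\,\left|\frac{\chi_{\rm pl}\;\chi}{\eps^2\,\cF(\nu_*)\,\cG(\nu)}-1\right|+\Big|k-K_1(\nu_*)-K_2(\nu)-\frac12\Big|\,\right\}=0 .
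\end{equation}
Moreover, as $\eps\to0$:
\begin{itemize}
\item[$(i)$] if $\nu_*\to0$, then
\[
\frac\chi{\nu\sqrt\eps}\to\frac{c_b}{\sqrt{2\pi}}\Big(\frac9{4\sqrt2}-\frac1{2m_0}\Big),\qquad k\to\frac52-\frac1{\sqrt2\,m_0}\approx1.173;
\]
\item[$(ii)$] if $\nu_*\to\infty$ and $\nu\to0$, then $\chi/\eps^2\to\chi_{\rm pl}$ and $k\to-1/2$;
\item[$(iii)$] if $\nu\to\infty$, then
\[
\frac\chi{\nu\,\eps^2}\to\frac{25}\kappa\sum_{m\ne0}|\hat b_m|^2,\qquad
k\to\frac{\int(5v_3\widehat V-U)\,\widehat WM\dd v}{\int W\,\widehat WM\dd v}.
\]
\end{itemize}
In particular, $\chi\asymp\min(\nu\sqrt\eps,\eps^2)+\nu\eps^2$ for all small $\eps$ and all $\nu>0$.
\end{theorem}

The number $\frac34c_b\sqrt\eps$ is the effective fraction of trapped particles, usually quoted as $1.46\sqrt\eps$ for $b=1+\cos\theta$. Items $(i)$ and $(ii)$ are then the formulas of \cite{RHH} and \cite{GS,HH}.

\subsection{Preliminary properties}
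We first check that $\cL^{-1}$ produces test functions.

\begin{lemma}\label{lem:inv}
If $S$ is an axisymmetric polynomial with $\Pi S=0$, there is a unique $f=\cL^{-1}S\in\cH$ such that $\Pi f=0$ and $e(f,g)=\int SgM\dd v$ for all $g\in\cH$. Moreover $f\in\cH_\infty$.
\end{lemma}

\begin{proof}
Existence and uniqueness follow from \eqref{coer}. The radial weight $\varpi=\la v\ra^N/(1+\la v\ra^N/R)$ is bounded and satisfies $|\nabla\varpi|\le N\varpi/\la v\ra$. Taking $g=\varpi^2f$, we get
\[
e_0(\varpi f,\varpi f)=\int S\varpi^2fM\dd v+e_1(f,\varpi^2f)+\int\sigma_\parallel|\nabla\varpi|^2f^2M\dd v .
\]
By \eqref{coer} and the decay of $M$, the first two terms on the right are bounded uniformly in $R$, and so is $\Pi(\varpi f)$. Using \eqref{coer} again,
\[
\|\varpi f\|_\cH^2\le C_N+C_N\int\la v\ra^{-5}\varpi^2f^2M\dd v .
\]
The large velocities in the last integral are absorbed by the left hand side. We conclude by letting $R\to\infty$.
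\end{proof}

For $f\in\cX$ we set $\|\cT f\|_{\cX'}=\sup\{\la f,\cT\varphi\ra:\varphi\in\cC,\ \|\varphi\|_\cX\le1\}$.

\begin{lemma}\label{lem:energy}
Let $0\le\eps\le\eps_0$. If $f\in\cX$ solves $\cT f+\nu\cL f=S$ with $\la v\ra S\in L^2(M\mathrm dv\dd\theta)$, then $\nu\,\cE(f,f)=\la S,f\ra$.
\end{lemma}

\begin{proof}
We have $J^{1/2}\cT J^{-1/2}=v_3\partial_\theta+\frac{J'}{2J}D$, where $D=r(1-\xi^2)\partial_\xi-r\xi$ is antisymmetric in $L^2(\mathrm d\xi)$. Let $\tilde f=J^{1/2}f$, let $\tilde f_\eta$ be its convolution with an even mollifier in $\theta$ of width $\eta$, and take $\varphi=\zeta(r/R)J^{-1/2}\tilde f_\eta\in\cC$, with $\zeta$ as in Lemma \ref{lem:skew}. The term $v_3\partial_\theta$ does not contribute to $\la f,\cT\varphi\ra$. As $\eta\to0$, the other term tends to $\iint\zeta(r/R)\frac{J'}{2J}\tilde fD\tilde f\,M\dd v\dd\theta=0$. Since $\varphi\to f$ in $\cX$ when $\eta\to0$ and then $R\to\infty$, the identity follows.
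\end{proof}

The hydrodynamic part is controlled through the moment equations, as in \cite{Guo,DMS}. Each $f\in\cX$ decomposes uniquely as
\[
f=n(\theta)+\tau(\theta)\,a+j(\theta)\,w+f^\perp,
\]
with $j=0$ if $Z>0$. We denote by $\bar n,\bar\tau,\bar\jmath$ the means over $\T$.

\begin{lemma}\label{lem:macro}
For all $f\in\cX$,
\[
\|f-\bar n-\bar\tau a-\bar\jmath\,w\|_\cX+\eps\,|\bar\jmath|\le C\big(\|f^\perp\|_\cX+\|\cT f\|_{\cX'}\big).
\]
\end{lemma}

\begin{proof}
The function $W$ has zero mean in $\xi$. The integrals of $v_3^2M$, $av_3^2M$ and $a^2v_3^2M$ equal $1$, $0$ and $5/2$. For $\eta\in H^1(\T)$, formula \eqref{Tu} therefore gives
\[
\Big|\la f,\cT(\eta w)\ra-\int n\eta'\dd\theta\Big|+\Big|\la f,\cT(\eta aw)\ra-\frac52\int\tau\eta'\dd\theta\Big|\le C\|f^\perp\|_\cX\|\eta\|_{H^1}.
\]
If $Z=0$, we also have $\la f,\cT\eta\ra=\int j\eta'\dd\theta$. Choosing for $\eta$ the zero mean primitives of $n-\bar n$, $\tau-\bar\tau$ and $j-\bar\jmath$, we obtain the bound on $f_1=f-\bar n-\bar\tau a-\bar\jmath w$.

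Next, $\varphi=b_\eps'W$ satisfies $\bar\jmath\,\la\cT w,\varphi\ra=\la f_1,\cT\varphi\ra-\la f,\cT\varphi\ra$. Since $\la\cT w,\varphi\ra\ge\eps/C$ by \eqref{Tu}, this bounds $\eps|\bar\jmath|$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:wp}]
In this proof constants may depend on $\eps$ and $\nu$. For $\varphi\in\cC$, the functional $\ell_\varphi(f)=\nu\cE(f,\varphi)-\la f,\cT\varphi\ra$ is bounded on $\cX$ and vanishes on $\cN$. Let $d$ be the distance from $\varphi$ to $\cN$ in $\cX$. Then
\[
\|\varphi^\perp\|_\cX^2\le C\ell_\varphi(\varphi)\le C\|\ell_\varphi\|\,d,\qquad\|\cT\varphi\|_{\cX'}\le\|\ell_\varphi\|+C\|\varphi^\perp\|_\cX,
\]
and Lemma \ref{lem:macro} yields $d\le C\|\ell_\varphi\|$. As $\cT u$ is orthogonal to $\cN$, we get $|\la\cT u,\varphi\ra|\le C\|\ell_\varphi\|$. By the Hahn--Banach theorem there is $h\in\cX$ with $\ell_\varphi(h)=-\la\cT u,\varphi\ra$ for all $\varphi\in\cC$, which is \eqref{weak}. Uniqueness modulo $\cN$ follows from Lemmas \ref{lem:energy} and \ref{lem:macro}. For $Z=0$, taking $\varphi=\eta(\theta)$ in \eqref{weak} shows that $k$ is constant.
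\end{proof}

If $\varphi\in\cC$ is odd, then $\la u,\cT(\varphi-\tilde u)\ra=0$ by parity. Testing \eqref{weak} against $\varphi-\tilde u$, and using Lemma \ref{lem:energy}, we obtain the two identities
\begin{equation}\label{rep}
\chi(u,\tilde u)=\nu\,\cE(h,\varphi-\tilde u)-\la h-kw,\cT\varphi\ra,\qquad\chi(u,u)=\nu\,\cE(h,h).
\end{equation}

\subsection{Proof of Theorem \ref{th:weak}}
We argue along a sequence $(\eps,\nu)$. Since the limits are identified uniquely, we may pass to subsequences. We choose
\[
(\delta,\omega)=(\sqrt\eps,0)\ \text{ if }\lambda<\infty,\qquad(\delta,\omega)=(\nu^{1/3},1)\ \text{ if }\lambda=\infty,
\]
and set $p_\eps=\eps/\delta^2$ and $q_\eps=\nu/\delta^3$. Then $\delta\to0$ and $\omega\le q_\eps$. The pair $(p_\eps,q_\eps)$ tends to $(p,q)=(1,\lambda)$ in the first case, and to $(p,q)=(0,1)$ in the second one.

Let $\xi=\delta y$ and $\beta=\sqrt{1-\delta^2y^2}$. We define
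\[
g_\eps(r,\theta,y)=\frac{\delta^2}\eps\,\beta\,(\partial_\xi h^\perp)(\theta,r,\delta y)\quad\text{for }|y|<1/\delta,
\]
and extend it by zero. In the space $\cY=L^2\big((0,\infty),r\Lambda\,\mathrm dm;L^2(\Omega)\big)$, formula \eqref{e0} gives
\begin{equation}\label{gbound}
\|g_\eps\|_\cY\le R_\eps:=\eps^{-1}\delta^{3/2}\,\|h^\perp\|_\cX .
\end{equation}
As before, $(\cdot,\cdot)$ is the scalar product of $L^2(\Omega)$, now taken at fixed $r$.

\medskip
\emph{Step 1: test functions concentrated in the layer.} Let $f=\rho(r)\,\phi_\eps(\theta,\xi/\delta)$, where $\rho\,\xi\in\cH_\infty$ is fixed and $\phi_\eps$ is of class $C^1$ with
\begin{equation}\label{decay}
|\phi_\eps|\le C\la y\ra^{-1},\qquad|\partial_y\phi_\eps|\le C\la y\ra^{-2}\qquad\text{for }|y|\le1/\delta .
\end{equation}
Then $f\in\cC$. Both $\int\sigma_\parallel|\partial_rf|^2M\dd v$ and $\|\nabla_vf\|_{L^1(M\mathrm dv)}$ are bounded uniformly in $\eps$ and $\theta$. Since $\cE(h,f)=\cE(h^\perp,f)$, we deduce from \eqref{e0} and \eqref{coer} that
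\begin{equation}\label{coll}
\frac{\delta^2}\eps\,\cE(h,f)=\int r\Lambda\,\rho\,\big(g_\eps,J\beta\,\partial_y\phi_\eps\big)\dd m+O\big(\delta^{1/2}R_\eps\big).
\end{equation}
Thus the radial and the nonlocal parts of the Landau operator are of lower order.

Suppose next that $\varphi\in\cC$ satisfies $J\cT\varphi=r\rho(r)\,(\partial_y\Xi)(\theta,\xi/\delta)$, where $\Xi$ is supported in a fixed compact subset of $\Omega$. Since $\partial_\xi(h-kw)=\partial_\xi h^\perp$, an integration by parts in $y$ gives, for small $\delta$,
\begin{equation}\label{stream}
\la h-kw,\cT\varphi\ra=-\eps\int r\rho\,\big(g_\eps,\Xi/\beta\big)\dd m .
\end{equation}
Such functions $\varphi$ will be built from the exact identities
\begin{equation}\label{exact}
J\,\cT\Big(\frac FJ\Big)=r\Big[\xi\,\partial_\theta F+\frac{J'}{2J}\,\partial_\xi\big((1-\xi^2)F\big)\Big],\qquad\cT P=0,
\end{equation}
where $F=F(\theta,\xi)$ is arbitrary and $P=1-(1-\xi^2)J=\delta^2(y^2-p_\eps\beta^2b_\eps)$.

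\medskip
\emph{Step 2: representation of the fluxes and a priori bound.} Consider the odd function
\[
F_\eps=\delta\,\sgn(\xi)\,\Gamma(P/\delta^2)+\omega\,\delta\,\vartheta(\xi/\delta)/J .
\]
It is smooth, because $b_\eps\ge0$ makes its first term vanish near $\xi=0$. By \eqref{exact},
\[
J\,\cT F_\eps=\eps\,r\,\partial_y\Theta_\eps,\qquad\Theta_\eps=\frac{\omega\,b_\eps'\,\beta^2\,\vartheta}{2J}.
\]
Using $y=\vartheta+\sgn(y)\Gamma(y^2)$, we also find $F_\eps-J\xi=(\eps/\delta)\,\psi_\eps(\theta,\xi/\delta)$, where
\[
\psi_\eps=-\beta^2b_\eps\sgn(y)\int_0^1\Gamma'\big(y^2-tp_\eps\beta^2b_\eps\big)\dd t+\frac{\omega/J-1}{p_\eps}\,\vartheta-\delta^2b_\eps\,y .
\]
The coefficient of $\vartheta$ equals $-1$ if $\omega=0$, and $-\delta^2b_\eps/J$ if $\omega=1$. We have $|\Gamma'(t)|\le C\la t\ra^{-1/2}$ and $|\Gamma''(t)|\le C\la t\ra^{-3/2}$, and $\delta\le C\la y\ra^{-1}$ for $|y|\le1/\delta$. Hence $\psi_\eps$ satisfies \eqref{decay}. By dominated convergence, the functions $J\beta\,\partial_y\psi_\eps$ and $\Theta_\eps/\beta$, extended by zero, converge in $L^2(\Omega)$ to the functions $\partial_y\psi^{p,\omega}$ and $\Theta^\omega$ of \eqref{corr}.

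We now apply \eqref{rep} with $\varphi=r\tilde c\,F_\eps$. We have
\[
\varphi-\tilde u=\frac\eps\delta\,r\tilde c\,\psi_\eps+\tilde c^{\,-}v_3\,(J-1/J),
\]
and the last term is $O(\eps)$ in $\cX$. Formulas \eqref{coll} and \eqref{stream} with $\rho=r\tilde c$ give
\begin{equation}\label{flux}
\frac{\chi(u,\tilde u)}{\eps^2}=\int r^2\tilde c\;\big(g_\eps,\ q_\eps\Lambda\,J\beta\,\partial_y\psi_\eps+\Theta_\eps/\beta\big)\dd m+O\big(q_\eps\,\delta^{1/2}R_\eps\big).
\end{equation}
The assumption $\tilde cv_3\in\cH_\infty$ implies
\begin{equation}\label{weights}
\int\frac{r^4\,\tilde c^2\,(\Lambda^2+1)}{r\Lambda}\dd m=\int\Big(\sigma_\perp+\frac{r^6}{\sigma_\perp}\Big)\tilde c^2\dd m<\infty .
\end{equation}
Since $\omega\le q_\eps$, the right hand side of \eqref{flux} is thus at most $Cq_\eps R_\eps$. For $\tilde u=u$, the left hand side is at least $q_\eps R_\eps^2/C$, by \eqref{rep} and \eqref{coer}. Therefore $R_\eps\le C$, and by \eqref{gbound} we may assume that $g_\eps\rightharpoonup g$ in $\cY$.

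\medskip
\emph{Step 3: the limit equation.} Let $\phi$ be admissible and $\rho\in C_c^\infty(0,\infty)$, and take $\varphi=\rho\,\phi(\theta,\xi/\delta)/J$. By \eqref{exact}, formula \eqref{stream} applies with $\Xi=\delta\,\Psi^\eps$, where
\[
\Psi^\eps=\int_{-\infty}^yy'\,\partial_\theta\phi\dd y'+\frac{p_\eps\,b_\eps'\,\beta^2}{2J}\,\phi\ \longrightarrow\ \Psi_p\phi\quad\text{uniformly}.
\]
On the support of $\varphi$, formula \eqref{Tu} gives $\eps^{-1}\cT(u+kw)=\frac12r^2(c+k)\,b'+(1+|k|)\,o(1)$. We write \eqref{weak} as
\[
\nu\,\cE(h,\varphi)-\la h-kw,\cT\varphi\ra+\la\cT(u+kw),\varphi\ra=0
\]
and divide by $\eps\delta$. With \eqref{coll}, this yields
\begin{equation}\label{approx}
\int r\rho\,\Big[\big(g_\eps,\Psi_p\phi+q\Lambda\,\partial_y\phi\big)+\frac r2\,(c+k)\int_\Omega b'\phi\Big]\dd m=(1+|k|)\,o(1).
\end{equation}
Choose first $\rho\ge0$ not identically zero, and $\phi=b'\phi_0(y)$ with $\phi_0$ even and of integral one. The coefficient of $k$ on the left is then positive, so $k$ is bounded. We may assume that $k\to k^*$.

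We now pass to the limit in \eqref{approx}, for all $\rho$ and for a countable dense set of admissible functions. For almost every $r$ and all admissible $\phi$, we obtain
\begin{equation}\label{limit}
\big(g(r),\Psi_p\phi+q\Lambda(r)\,\partial_y\phi\big)=-\frac{r\,(c(r)+k^*)}2\int_\Omega b'\phi .
\end{equation}

\medskip
\emph{Step 4: identification of the limit.} Suppose first that $\lambda>0$, so that $q>0$. By \eqref{limit} and Theorem \ref{th:layer}, $g(r)=r(c+k^*)\,g_{p,q\Lambda(r)}$. Thanks to \eqref{weights}, we may pass to the limit in \eqref{flux}. Using \eqref{rep:layer}, and Theorem \ref{th:layer}$(i)$ when $\lambda=\infty$, we find
\[
\frac{\chi(u,\tilde u)}{\eps^2}\to\int r^3\,\tilde c\,(c+k^*)\;q\Lambda\,\|g_{p,q\Lambda}\|^2\dd m=\int(c+k^*)\,\tilde c\dd\mu_\lambda .
\]

Suppose now that $\lambda=0$. For $\gamma,\rho\in C_c^\infty(0,\infty)$, the function $f=\rho\sgn(\xi)\gamma(P/\delta^2)$ satisfies $\cT f=0$. Hence $\cE(h,f)=0$ by \eqref{weak}. Passing to the limit in \eqref{coll}, we see that $g(r)$ satisfies condition $(b)$ of Lemma \ref{lem:banana} for almost every $r$. Condition $(a)$, with $s=r(c+k^*)$, is \eqref{limit}. Here $\Theta_\eps=0$ and $\eps^2q_\eps=\nu\sqrt\eps$, so dividing \eqref{flux} by $q_\eps$ gives
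\[
\frac{\chi(u,\tilde u)}{\nu\sqrt\eps}\to\int r^2\Lambda\,\tilde c\,\big(g,\partial_y\psi^{1,0}\big)\dd m=\int(c+k^*)\,\tilde c\dd\mu_0 .
\]

It remains to determine $k^*$ when $Z=0$. The force $\tilde u=v_3J$ has profile $1$ and takes its values in the kernel of $e$. By \eqref{rep} with $\varphi=\tilde u$ and \eqref{weak}, $\chi(u,\tilde u)=-\nu\cE(h,\tilde u)=0$. The limits just obtained then give $\int(c+k^*)\dd\mu_\lambda=0$, that is, $k^*=k_\lambda$. \qed

\subsection{Proof of Theorem \ref{th:ion}}
We treat in turn the cases where $\nu$ tends to zero, to infinity and to a positive number, and then gather them.

\medskip
\emph{Step 1: weak collisions.} Theorem \ref{th:weak} with $c=\tilde c=a$ shows that $\chi/\eps^2\to\cF(\lambda)>0$ and $k\to K_1(\lambda)$ when $\nu_*\to\lambda\in(0,\infty)$. For $\lambda=0$ we have $\mathrm d\mu_0=c_b(2\pi)^{-1/2}rG'e^{-r^2/2}\dd r$, and the formula for $G'$ gives
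\[
I(t):=\int_0^\infty rG'(r)\,e^{-tr^2/2}\dd r=\frac{\sqrt{1+t}}t-\operatorname{arsinh}\frac1{\sqrt t},\qquad I'(t)=-\frac1{t^2\sqrt{1+t}} .
\]
Up to the factor $c_b/\sqrt{2\pi}$, the moments of order $0$, $1$ and $2$ of $r^2/2$ under $\mu_0$ are therefore $I(1)=m_0$, $-I'(1)=1/\sqrt2$ and $I''(1)=9/(4\sqrt2)$. This proves $(i)$.

For $\lambda=\infty$ and $s=r^2/2$, we have $\mathrm d\mu_\infty=4\Phi(\infty)(2\pi)^{-1/2}s^2e^{-s}\dd s$. This measure has mass $8\Phi(\infty)/\sqrt{2\pi}$, and after normalization $s$ has mean $3$ and variance $3$. This proves $(ii)$.

\medskip
\emph{Step 2: a fluid approximation.} Let
\[
Q=\frac52\Big(\frac{Q_0}J-J\Big),\qquad Q_0=\frac{\int J\dd\theta}{\int J^{-1}\dd\theta}.
\]
Then $Q$ has zero mean, and $Q/\eps\to-5(b-\hat b_0)$ in $C^1(\T)$. We claim that, for all $\nu>0$,
\begin{equation}\label{fluid}
\|h^\perp-Q\widehat V\|_\cX\le C\,\eps/\nu .
\end{equation}
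Let $\tau_0$ be a periodic primitive of $Q/\kappa$, so that $\cL(Q\widehat V)=\cT(\tau_0a)$. Then $f=h-Q\widehat V+\nu\tau_0a$ solves
\[
\cT f+\nu\cL f=-\cT\varphi,\qquad\varphi=u+Q\widehat V .
\]
The function $\varphi$ is odd, with $\int\varphi v_3M\dd v=0$ and $J\int\varphi\,av_3M\dd v=5Q_0/2$. Hence $\cT\varphi$ is orthogonal to every function $n(\theta)+\tau(\theta)a+j(\theta)w$. Moreover $\la v\ra\cT\varphi$ is $O(\eps)$ in $L^2(M\mathrm dv\dd\theta)$, by \eqref{Tu} and Lemma \ref{lem:inv}. Lemma \ref{lem:energy} then gives
\[
\nu\,\cE(f,f)=-\la\cT\varphi,f^\perp\ra\le C\eps\|f^\perp\|_\cX,
\]
which proves \eqref{fluid}.

Let now $\nu\to\infty$. By \eqref{fluid}, $h^\perp/\eps\to-5(b-\hat b_0)\widehat V$ in $\cX$. Since $\chi=\nu\cE(h^\perp,h^\perp)$ and $e(\widehat V,\widehat V)=1/\kappa$, the first limit in $(iii)$ follows. For the second one, we observe that \eqref{weak} with $\varphi=w$ gives, for every $\nu$,
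\begin{equation}\label{visc}
\la h,\cT w\ra=0 .
\end{equation}
The even function $\varphi=b_\eps'J^{-2}\widehat W$ therefore satisfies $\cE(h,\varphi)=\eps^{-1}\la h,\cT w\ra=0$, and \eqref{weak} becomes $\la\cT u+k\cT w,\varphi\ra=\la h^\perp,\cT\varphi\ra$. After division by $\eps\int|b'|^2\dd\theta$, the three quantities $\la\cT u,\varphi\ra$, $\la\cT w,\varphi\ra$ and $\la h^\perp,\cT\varphi\ra$ converge respectively to
\[
\int U\widehat WM\dd v,\qquad\int W\widehat WM\dd v>0,\qquad5\int v_3\widehat V\widehat WM\dd v .
\]
This completes the proof of $(iii)$.

\medskip
\emph{Step 3: the second transition.} Let $\nu\to\nu_0\in(0,\infty)$. By \eqref{fluid}, $\|h^\perp\|_\cX\le C\eps$, and the equation gives $\|\cT h\|_{\cX'}\le C\eps$. We normalize $h$ by $\bar n=\bar\tau=0$. Lemma \ref{lem:macro} shows that $k$ is bounded and that $(h-kw)/\eps$ is bounded in $\cX$. By \eqref{weak}, \eqref{Tu} and \eqref{visc}, every weak limit $(H,K_2)$ of $((h-kw)/\eps,k)$ solves \eqref{flat} with $\nu=\nu_0$. Along the corresponding subsequence,
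\[
\frac\chi{\eps^2}=-\Big\la\frac{h-kw}\eps,\,b_\eps'U\Big\ra\to-\iint b'UHM\dd v\dd\theta .
\]
In particular \eqref{flat} has a solution.

The difference $(H,K_2)$ of two solutions solves \eqref{flat} with $U$ replaced by $0$. Lemma \ref{lem:energy} with $\eps=0$ and the first constraint give $H=\Pi H$. Then $v_3\partial_\theta H=-K_2b'W$ is an identity between polynomials in $v$. Setting $v_3=0$, we get $K_2=0$. Hence $\partial_\theta H=0$, and $H=0$ by the second constraint. This proves uniqueness, so that $\chi/\eps^2\to\cG(\nu_0)$ and $k\to K_2(\nu_0)$.

For the solution itself, the same energy identity gives $\cG(\nu_0)=\nu_0\int e(H,H)\dd\theta$. If this vanished, $U+K_2W$ would vanish on $\{v_3=0\}$, where it equals $r^2(a+K_2)/2$. Hence $\cG(\nu_0)>0$.

\medskip
\emph{Step 4: uniformity.} Let $\lambda_j\in(0,\infty)$ tend to $\lambda\in[0,\infty]$. By Step 1 we can choose $\eps_j\le1/j$ so small that $\nu_j=\lambda_j\eps_j^{3/2}\le1/j$ and that, at $(\eps_j,\nu_j)$,
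\[
\Big|\frac\chi{\eps_j^2\,\cF(\lambda_j)}-1\Big|+|k-K_1(\lambda_j)|\le\frac1j .
\]
Applying Step 1 to the sequence $(\eps_j,\nu_j)$, we find that $\cF$ and $K_1$ are continuous. We also find that $(\cF(\lambda)/\lambda,K_1(\lambda))$ tends to the two limits in $(i)$ as $\lambda\to0$, and that $(\cF,K_1)\to(\chi_{\rm pl},-1/2)$ as $\lambda\to\infty$.

The same diagonal argument, based on Step 3, shows that $\cG$ and $K_2$ are continuous. It shows as well that $(\cG,K_2)\to(\chi_{\rm pl},-1/2)$ as $\nu\to0$, and that $(\cG(\nu)/\nu,K_2(\nu))$ tends to the two limits in $(iii)$ as $\nu\to\infty$.

Finally, every sequence $(\eps,\nu)$ with $\eps\to0$ has a subsequence along which $\nu$ and $\nu_*$ converge in $[0,\infty]$. Along it, either $\nu\to0$, or $\nu$ stays away from zero and $\nu_*\to\infty$. In each case, Steps 1--3 and the limits above show that the expression in braces in \eqref{uniform} tends to zero. This proves \eqref{uniform}. The last assertion of the theorem follows from $\cF(\lambda)\asymp\min(\lambda,1)$ and $\cG(\nu)\asymp1+\nu$. \qed

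\section{Conclusion and perspectives}

We have derived the three regimes of neoclassical transport and their transitions from the linear drift-kinetic equation, with the exact Landau operator and for any smooth profile of the field strength. In the weakly collisional range, the geometry acts on every coefficient through the single function $\Phi$. The proof also justifies the usual replacement of the Landau operator by pitch-angle scattering, with momentum restored by the constant $k$. At leading order, the remaining parts of the operator enter only through the Spitzer function.

Two questions are left open. The first one is the rate of convergence in \eqref{uniform}, which our compactness argument does not provide. A related problem is to justify the correction of relative order $\sqrt{\nu_*}$ to the banana law, predicted in \cite{HR}. The second question concerns stellarators. There the radial drift is in general no longer of the form $\cT u$, and fluxes of order $1/\nu$ are expected.

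\begin{thebibliography}{99}

\bibitem{AAMN} D.~Albritton, S.~Armstrong, J.-C.~Mourrat and M.~Novack. Variational methods for the kinetic Fokker--Planck equation. \emph{Anal. PDE} 17 (2024).

\bibitem{BCT} R.~J.~Bickerton, J.~W.~Connor and J.~B.~Taylor. Diffusion driven plasma currents and bootstrap tokamak. \emph{Nature Phys. Sci.} 229 (1971), 110.

\bibitem{CH} C.~S.~Chang and F.~L.~Hinton. Effect of finite aspect ratio on the neoclassical ion thermal conductivity in the banana regime. \emph{Phys. Fluids} 25 (1982), 1493.

\bibitem{DL} P.~Degond and M.~Lemou. Dispersion relations for the linearized Fokker--Planck equation. \emph{Arch. Ration. Mech. Anal.} 138 (1997), 137--167.

\bibitem{DMS} J.~Dolbeault, C.~Mouhot and C.~Schmeiser. Hypocoercivity for linear kinetic equations conserving mass. \emph{Trans. Amer. Math. Soc.} 367 (2015), 3807--3828.

\bibitem{MONKES} F.~J.~Escoto, J.~L.~Velasco, I.~Calvo, M.~Landreman and F.~I.~Parra. MONKES: a fast neoclassical code for the evaluation of monoenergetic transport coefficients. arXiv:2312.12248.

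\bibitem{Frei} B.~J.~Frei. Local neoclassical calculations using a Hermite--Laguerre velocity-space basis with advanced collision operators. arXiv:2610.38906.

\bibitem{GS} A.~A.~Galeev and R.~Z.~Sagdeev. Transport phenomena in a collisionless plasma in a toroidal magnetic system. \emph{Sov. Phys. JETP} 26 (1968), 233.

\bibitem{Guo} Y.~Guo. The Landau equation in a periodic box. \emph{Comm. Math. Phys.} 231 (2002), 391--434.

\bibitem{Hab} R.~Haberman. Critical layers in parallel flows. \emph{Stud. Appl. Math.} 51 (1972), 139--161.

\bibitem{HP} M.~Hairer and G.~A.~Pavliotis. From ballistic to diffusive behavior in periodic potentials. \emph{J. Stat. Phys.} 131 (2008), 175--202.

\bibitem{Haz} R.~D.~Hazeltine. Rotation of a toroidally confined, collisional plasma. \emph{Phys. Fluids} 17 (1974), 961.

\bibitem{HeS} P.~Helander and D.~J.~Sigmar. \emph{Collisional Transport in Magnetized Plasmas}. Cambridge University Press, 2002.

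\bibitem{HH} F.~L.~Hinton and R.~D.~Hazeltine. Theory of plasma transport in toroidal confinement systems. \emph{Rev. Mod. Phys.} 48 (1976), 239--308.

\bibitem{HR} F.~L.~Hinton and M.~N.~Rosenbluth. Transport properties of a toroidal plasma at low-to-intermediate collision frequencies. \emph{Phys. Fluids} 16 (1973), 836.

\bibitem{HiS} S.~P.~Hirshman and D.~J.~Sigmar. Neoclassical transport of impurities in tokamak plasmas. \emph{Nucl. Fusion} 21 (1981), 1079.

\bibitem{LE} M.~Landreman and D.~R.~Ernst. Local and global Fokker--Planck neoclassical calculations showing flow and bootstrap current modification in a pedestal. \emph{Plasma Phys. Control. Fusion} 54 (2012), 115006.

\bibitem{MS} C.~Mouhot and R.~M.~Strain. Spectral gap and coercivity estimates for linearized Boltzmann collision operators without angular cutoff. \emph{J. Math. Pures Appl.} 87 (2007), 515--535.

\bibitem{PS} D.~Pfirsch and A.~Schl\"uter. Report MPI/PA/7/62, Max-Planck-Institut f\"ur Physik und Astrophysik, Munich, 1962.

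\bibitem{RCH} J.~M.~Rawls, M.~S.~Chu and F.~L.~Hinton. Transport properties of a toroidal plasma at intermediate-to-high collision frequencies. \emph{Phys. Fluids} 18 (1975), 1160.

\bibitem{vRH} W.~I.~van Rij and S.~P.~Hirshman. Variational bounds for transport coefficients in three-dimensional toroidal plasmas. \emph{Phys. Fluids B} 1 (1989), 563.

\bibitem{RHH} M.~N.~Rosenbluth, R.~D.~Hazeltine and F.~L.~Hinton. Plasma transport in toroidal confinement systems. \emph{Phys. Fluids} 15 (1972), 116.

\bibitem{SAL} O.~Sauter, C.~Angioni and Y.~R.~Lin-Liu. Neoclassical conductivity and bootstrap current formulas for general axisymmetric equilibria and arbitrary collisionality regime. \emph{Phys. Plasmas} 6 (1999), 2834.

\bibitem{TPCC} S.~Trinczek, F.~I.~Parra, P.~J.~Catto and I.~Calvo. Strong gradient neoclassical transport in the plateau regime. arXiv:2603.14433.

\bibitem{Vil} C.~Villani. Hypocoercivity. \emph{Mem. Amer. Math. Soc.} 202 (2009), no.~950.

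\bibitem{ZK} V.~E.~Zakharov and V.~I.~Karpman. On the nonlinear theory of the damping of plasma waves. \emph{Sov. Phys. JETP} 16 (1963), 351.

\end{thebibliography}

\end{document}
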